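\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mthm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\s}{\mathbf{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\title{A Stable Affine Isoperimetric Inequality in Every Even Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The analytic affine isoperimetric inequality of Chen, Howard, Lutwak, Yang and Zhang is given a remainder term of optimal order. The sharp affine isoperimetric inequality behind it is extended, with such a remainder, to all closed convex curves in $\R^{2n}$. The proof also settles conjectures of Tabachnikov and of Ogranovich.
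\end{abstract}

\maketitle

\section{Introduction.}

In \cite{CHLYZ}, Chen, Howard, Lutwak, Yang and Zhang proved an inequality for pairs of functions on the circle that contains the planar affine isoperimetric and Blaschke--Santal\'o inequalities. In this article we add to it a remainder term of the best possible order. We obtain the remainder from a new sharp inequality that holds for curves in every even dimension.

Let $\s=\R/2\pi\Z$, let $\av f$ denote the mean of $f$ over $\s$, and put $e(\theta)=(\cos\theta,\sin\theta)$. For $u,v\in H^1(\s)$ write
$$
Q(u,v)=\int_\s (uv-u'v')\,d\theta,\qquad Q(u)=Q(u,u).
$$
The main theorem of \cite{CHLYZ}, which extends an inequality of Lutwak \cite{Lutwak}, says that if $F\in L^1(\s)$ and $h\in H^1(\s)$ are non-negative and $\int_\s Fe\,d\theta=0$, then
\begin{equation}\label{old}
\Big(\int_\s Fh\,d\theta\Big)^2\ge\frac1{4\pi^2}\Big(\int_\s F^{2/3}\,d\theta\Big)^3Q(h).
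\end{equation}

Let $K$ be a plane convex body with area $|K|$ and affine perimeter $\Omega(K)$, and let $K^s$ be its polar about the Santal\'o point. H\"older's inequality and \eqref{old} give
\begin{equation}\label{classical}
\frac{\Omega(K)^3}{8\pi^2|K|}\le\frac{|K||K^s|}{\pi^2}\le1
\end{equation}
(see \cite[Section 4]{CHLYZ}). Stability estimates for such inequalities go back to B\"or\"oczky \cite{Bor}. If $\delta(K)$ is the logarithmic Banach--Mazur distance from $K$ to the disk, Ivaki \cite{Iv} bounded the gap in the second inequality below by a multiple of $\delta(K)^2$ for symmetric $K$, and of $\delta(K)^4$ in general. B\"or\"oczky, Patsalos and Saroglou \cite{BPS} recently found the optimal order in the symmetric difference metric, in all dimensions, again for symmetric bodies. We will obtain the optimal order $\delta(K)^2$ for every plane convex body.

The Euclidean isoperimetric inequality has a well-known extension to curves in higher dimensions. Schoenberg \cite{Sch} showed that if a closed convex curve in $\R^{2n}$ has length $L$ and its convex hull has volume $V$, then
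\begin{equation}\label{schoenberg}
\begin{gathered}
L^{2n}\ge(2\pi n)^n\,n!\,(2n)!\,V,\\
\text{with equality for the curve }\big(e(t),\tfrac12e(2t),\dots,\tfrac1ne(nt)\big).
\end{gathered}
\end{equation}
Our main result is the affine counterpart of \eqref{schoenberg}. We have not found it in the literature for any $n\ge2$, even for smooth curves and without a remainder.

The proof rests on a lower bound for geometric means of $k\times k$ determinants. For polygons and $k=2$ this bound is due to Ogranovich \cite{Og}, and the idea of averaging the logarithm of a Pl\"ucker relation over cyclic shifts is his. In the plane, a comparison of the area of a polygon with the product of the areas of its corner triangles appears in R\'enyi and Sulanke \cite{RS}.

\section{The main inequalities.}\label{sec:main}

A \emph{first harmonic} is a function $a\cos\theta+b\sin\theta$. For $g,h\in C(\s)$ let
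$$
d(g,h)=\inf\max\Big\{\Big\|\frac{g-\ell_1}{h_E}-1\Big\|_\infty,\ \Big\|\frac{\nu(h-\ell_2)}{h_E}-1\Big\|_\infty\Big\}.
$$
Here $\ell_1,\ell_2$ range over first harmonics, $\nu$ over $\R$, and $h_E$ over support functions of ellipses centered at the origin. Taking $E$ large shows that $d\le1$.

\begin{mthm}[Stable Analytic Affine Isoperimetric Inequality]\label{thm:plane}
Assume

i) $F\in L^1(\s)$ is non-negative and non-zero, and $\int_\s Fe\,d\theta=0$.

ii) $h\in H^1(\s)$, with no condition on its sign.

\noindent Let $g$ be a periodic solution of $g''+g=F$. Then
\begin{equation}\label{new}
\Big(\int_\s Fh\,d\theta\Big)^2\ge\frac{1+c\,d(g,h)^2}{4\pi^2}\Big(\int_\s F^{2/3}\,d\theta\Big)^3Q(h),
\end{equation}
where $c>0$ is an absolute constant. The exponent $2$ of $d(g,h)$ cannot be lowered.
\end{mthm}

Following Schoenberg, call a continuous $x\colon\s\to\R^{2n}$ a \emph{closed convex curve} if it lies in no hyperplane and every affine function changes sign at most $2n$ times around it. Let $V(x)$ be the volume of its convex hull. Put $\kappa=n(2n+1)$ and
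\begin{equation}\label{density}
\phi=|\det(x',x'',\dots,x^{(2n)})|^{1/\kappa}.
\end{equation}
Where $x$ has a Taylor expansion of order $2n$, the derivatives are read off from it. Elsewhere we set $\phi=0$. For a $C^{2n}$ curve, $\phi\,dt$ is the usual affine arc length. The model curve is
$$
z(t)=(e(t),e(2t),\dots,e(nt)).
$$

\begin{mthm}[Affine Isoperimetric Inequality in $\R^{2n}$]\label{thm:main}
Let $x$ be a closed convex curve in $\R^{2n}$ and let $\Omega=\int_\s\phi\,dt$. Then
\begin{equation}\label{iso}
V(x)\ge\varrho_n\Omega^{\kappa},\qquad
\varrho_n=\frac{(4\pi)^n\,n!}{(2\pi)^\kappa\,(2n)!\,\prod_{j=1}^{2n}j!}.
\end{equation}
Equality holds for the non-degenerate affine images of $z$, and only for curves that trace one of them. More precisely, if $\Omega>0$ and $\tau(t)=\frac{2\pi}\Omega\int_0^t\phi$, there is an affine map $B$ of $\R^{2n}$ with
\begin{equation}\label{stab}
V(x)\ge\varrho_n\Omega^\kappa\Big(1+c_n\max_t|Bx(t)-z(\tau(t))|^2\Big),
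\end{equation}
where $c_n>0$ depends only on $n$. The exponent $2$ cannot be lowered.
\end{mthm}

\begin{rem}
For $n=1$, \eqref{iso} reads $8\pi^2V\ge\Omega^3$. A closed curve changes sides of a hyperplane an even number of times, so there are no closed convex curves in odd dimensions. We do not determine the best values of $c$ and $c_n$.
\end{rem}

Section~\ref{sec:curves} shows how to approximate a convex curve by smooth ones. In Section~\ref{sec:plane} we derive Theorem~\ref{thm:plane} from the case $n=1$ of Theorem~\ref{thm:main}. The determinant inequality is the subject of Section~\ref{sec:det}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\section{Convex systems and convex curves.}\label{sec:curves}

Let $k\ge2$. A map $\Gamma\colon\R\to\R^k$ of class $C^{k-1}$ is a \emph{convex system} if
\begin{equation}\label{system}
\begin{gathered}
\Gamma(t+2\pi)=(-1)^{k-1}\Gamma(t),\\
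\det(\Gamma(t_1),\dots,\Gamma(t_k))>0\quad\text{for }t_1<\dots<t_k<t_1+2\pi,
\end{gathered}
\end{equation}
and its Wronskian $W=\det(\Gamma,\Gamma',\dots,\Gamma^{(k-1)})$ is positive. For a set $A=\{t_1,\dots,t_k\}$ of $k$ points of $\s$ put
$$
p(A)=|\det(\Gamma(t_1),\dots,\Gamma(t_k))|,\qquad
\sigma(A)=\prod_{i<j}\Big|2\sin\frac{t_j-t_i}2\Big|.
$$
By Vandermonde's formula, a suitable real basis of the span of the functions $e^{imt}$, $m=-\frac{k-1}2,-\frac{k-3}2,\dots,\frac{k-1}2$, is a convex system $\Theta$ with $p=\sigma$. Its Wronskian is $P_k=\prod_{j<k}j!$.

For $k=2n+1$, the map $(1,z)$ is a convex system with $p=2^{-n}\sigma$ and Wronskian $W_z=2^{-n}P_k$. The equality case of \eqref{schoenberg} gives $V(z)=(2\pi)^nn!/(2n)!$. Thus
\begin{equation}\label{rho}
\varrho_n=\frac{V(z)}{(2\pi)^\kappa W_z}.
\end{equation}

Call $y\colon\s\to\R^{2n}$ \emph{regular} if it is $C^\infty$ and $(1,y)$ is a convex system, possibly after a reflection of $y$. Write $W_y=\det(y',\dots,y^{(2n)})$. If $x$ is a closed curve lying in no hyperplane, call a measurable $\phi\ge0$ an \emph{affine density} for $x$ if there are regular curves $x_m$ with
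\begin{equation}\label{adm}
x_m\to x\ \text{ uniformly},\qquad \phi\le\liminf|W_{x_m}|^{1/\kappa}\ \text{ almost everywhere}.
\end{equation}
In Section~\ref{sec:proof} we prove \eqref{iso} and \eqref{stab} for \emph{every} affine density. By the next proposition this covers Theorem~\ref{thm:main}.

\begin{pro}\label{approx}
If $x$ is a closed convex curve, then \eqref{density} is an affine density for $x$.
\end{pro}

\begin{proof}
Let $\omega_m(u)$ be the multiple of $\cos^{2m}(u/2)$ with integral $1$ over $\s$, and let $x_m=\omega_m*x$. Then $x_m\to x$ uniformly, so $x_m$ lies in no hyperplane for large $m$. P\'olya and Schoenberg \cite[Theorem 1]{PS} proved that, unless $\omega_m*f$ vanishes identically, it has no more zeros on $\s$, counted with multiplicity, than $f$ has changes of sign. So a non-zero affine function has at most $2n$ zeros along $x_m$, counted with multiplicity. The determinants in \eqref{system} and the Wronskian of $(1,x_m)$ therefore never vanish. By continuity they all have one sign, and $x_m$ is regular.

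The rest is de la Vall\'ee Poussin's classical argument. Suppose $x$ has a Taylor expansion of order $2n$ at $t_0$, and let $\zeta$ be a trigonometric polynomial curve with the same expansion. Clearly $(\omega_m*\zeta)^{(j)}\to\zeta^{(j)}$. Differentiating $\omega_m$ and using $\cos(u/2)\le e^{-u^2/8}$ gives
$$
|\omega_m^{(j)}(u)|\le C_j\,m^{(j+1)/2}e^{-mu^2/16}\qquad(|u|\le\pi,\ m\ge j).
$$
As $(x-\zeta)(t_0+u)=o(u^{2n})$, it follows that $x_m^{(j)}(t_0)\to\zeta^{(j)}(t_0)$ for $j\le2n$. Hence $|W_{x_m}(t_0)|^{1/\kappa}\to\phi(t_0)$. At all other points $\phi=0$.
\end{proof}

\section{The inequality in the plane.}\label{sec:plane}

Theorem~\ref{thm:plane} has the following consequence, which needs no symmetry or smoothness.

\begin{cor}\label{BM}
There is an absolute constant $c'>0$ such that every plane convex body $K$ satisfies
$$
\frac{\Omega(K)^3}{8\pi^2|K|}\le\frac{|K||K^s|}{\pi^2}\le\frac1{1+c'\delta(K)^2}.
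$$
The exponent $2$ cannot be lowered for either ratio.
\end{cor}

\begin{proof}[Proof of \eqref{new}]
We may assume $Q(h)>0$. The function $g$ is $C^1$, and the closed curve $x=ge+g'e'$ has $x'=Fe'$, so it lies in no line. The Poisson means $F_m$ of $F$ are smooth and positive and tend to $F$ almost everywhere. The corresponding means $g_m$ of $g$ tend to $g$ in $C^1$. The curve $x_m=g_me+g_m'e'$ is regular, has $W_{x_m}=F_m^2$, and bounds a body with support function $g_m$ and area $Q(g_m)/2$. So $F^{2/3}$ is an affine density for $x$, and the convex hull of $x$ has support function $g$ and area $Q(g)/2$.

Put $\Omega=\int_\s F^{2/3}$, note that $\int_\s Fh=Q(g,h)$, and define $\eps$ by
\begin{equation}\label{factors}
1+\eps=\frac{4\pi^2Q(g,h)^2}{\Omega^3Q(h)}=\frac{4\pi^2Q(g)}{\Omega^3}\cdot\frac{Q(g,h)^2}{Q(g)Q(h)}.
\end{equation}
By \eqref{stab}, the first factor on the right is at least $1+c_1\eta^2$, where $\eta=\max|Bx-e\circ\tau|$. For the second we use the classical derivation of Minkowski's inequality from Wirtinger's. Write $h=\mu g+r$ with $\mu\in\R$ and $\av r=0$. Then $Q(r)\le0$ and
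\begin{equation}\label{mink}
Q(g,h)^2-Q(g)Q(h)=Q(g,r)^2-Q(g)Q(r)\ge-Q(g)Q(r)\ge0.
\end{equation}
Both factors in \eqref{factors} thus lie in $[1,1+\eps]$. We must show that $d(g,h)\le C\sqrt\eps$. As $d\le1$ and $\eta^2\le\eps/c_1$, we may assume $\eta<1$.

Since $\tau$ is onto, the support function of the convex hull of $Bx$ is within $\eta$ of $1$. In particular $B$ is invertible, and $\|(g-\ell_1)/h_E-1\|_\infty\le\eta$ for some $E$ and $\ell_1$. The group $SL(2,\R)$ acts on functions on $\s$ through their $1$-homogeneous extensions. This action preserves $d$, and it preserves $Q$ by \cite[Lemma 5.1]{CHLYZ}. After acting on $g$ and $h$ and rescaling $g$, we may therefore assume $h_E=1$. The second factor in \eqref{factors} is unchanged.

Apply \eqref{mink} in this position. It gives
$$
-Q(r)\le\eps Q(h)\le2\pi\eps\av h^2=2\pi\eps\mu^2\av g^2\le8\pi\eps\mu^2,
$$
and $\mu\ne0$ because $0<Q(h)\le2\pi\av h^2$. Let $\ell$ be the first harmonic in the Fourier series of $r$. By Cauchy--Schwarz,
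$$
\|r-\ell\|_\infty^2\le\sum_{|j|\ge2}\frac1{j^2-1}\cdot\frac{-Q(r)}{2\pi}\le6\eps\mu^2.
$$
Hence $\|\mu^{-1}(h-\ell-\mu\ell_1)-1\|_\infty\le\eta+\sqrt{6\eps}$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{BM}]
Put the origin at the Santal\'o point and let $h$ be the support function of $K$. Then $F=h^{-3}$ satisfies i), with $\int_\s Fh=\int_\s F^{2/3}=2|K^s|$ and $Q(h)=2|K|$. So \eqref{new} gives $|K||K^s|\le\pi^2/(1+cd^2)$, where $d=d(g,h)$. If $d\le\frac12$, then $\delta(K)\le\log\frac{1+d}{1-d}\le3d$. Otherwise $\delta(K)\le\log2\le3d$ by John's theorem. With \eqref{classical} this proves the inequalities.

For the last claim take $h=1+\eta\cos3\theta$ with $\eta>0$ small. Both ratios are $1-O(\eta^2)$. Suppose $h_E+\ell_1\le h\le\lambda h_E+\ell_2$. Then $h-h_E-\ell_1$ is non-negative and has mean at most $\lambda-1$. Since $h_E$ has period $\pi$, its third Fourier coefficient is $\eta/2$. Thus $\delta(K)\ge\log(1+\eta/2)$. This example also shows that the exponent in Theorem~\ref{thm:plane} is optimal.
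\end{proof}

\section{A family of determinant inequalities.}\label{sec:det}

\begin{mthm}\label{thm:det}
Let $\Gamma$ be a convex system in $\R^k$ with Wronskian $W$. For every set $A$ of $k$ points of $\s$,
\begin{equation}\label{GM}
\frac1{2\pi}\int_\s\log\frac{p(A+t)}{\sigma(A)}\,dt\ \ge\ \frac1{2\pi}\int_\s\log\frac{W(t)}{P_k}\,dt.
\end{equation}
For any given $A$, equality holds if and only if $\Gamma=uM\Theta$ for a positive function $u$ and a constant matrix $M$.
\end{mthm}

We treat curves and polygons together. Let $G$ be either $\R$ or $\frac{2\pi}N\Z$ with $N>k$, and let $\Gamma\colon G\to\R^k$ satisfy \eqref{system}. When $G=\R$, assume $\Gamma$ is a convex system. For a set $A$ of $k$ points of $G/2\pi\Z$ put $f(A)=\log(p(A)/\sigma(A))$, and let $\Lambda(A)$ be the mean of $f(A+t)$ over $t\in G/2\pi\Z$.

\begin{lem}\label{exchange}
Let $A=\{t_1,\dots,t_k\}$ and $U=\{u_1,\dots,u_k\}$, where
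$$
t_1<u_1\le t_2<u_2\le\dots\le t_k<u_k<t_1+2\pi.
$$
For each $j$ with $u_j\notin A$, let $A_j$ and $U_j$ be obtained from $A$ and $U$ by exchanging $t_1$ and $u_j$. Then, summing over these $j$,

(i) $p(A)p(U)=\sum_jp(A_j)p(U_j)$.

(ii) There are $\lambda_j>0$ with sum $1$ such that
$$
\Lambda(A)+\Lambda(U)\ge\sum_j\lambda_j\big(\Lambda(A_j)+\Lambda(U_j)\big).
$$
Equality implies $f(A)+f(U)=f(A_j)+f(U_j)$ for each $j$.
\end{lem}

\begin{proof}
(i) This is a Pl\"ucker relation, and only the signs need checking. By Cramer's rule, $\Gamma(t_1)$ is a combination of the $\Gamma(u_j)$ with coefficients $(-1)^{j-1}p(U_j)/p(U)$. Substitute this in $p(A)=\det(\Gamma(t_1),\dots,\Gamma(t_k))$. The terms with $u_j\in A$ vanish. In the others $u_j$ exceeds exactly $j-1$ of $t_2,\dots,t_k$, so $\det(\Gamma(u_j),\Gamma(t_2),\dots,\Gamma(t_k))=(-1)^{j-1}p(A_j)$.

(ii) Put $\lambda_j=\sigma(A_j)\sigma(U_j)/(\sigma(A)\sigma(U))$. These sum to $1$ by (i) applied to $\Theta$, and they do not change when $A$ and $U$ are shifted together. Now (i) reads
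$$
e^{f(A)+f(U)}=\sum_j\lambda_je^{f(A_j)+f(U_j)}.
$$
Take logarithms, use their strict concavity, and average over all shifts.
\end{proof}

\begin{pro}\label{discrete}
Let $G=\delta\Z$ with $\delta=2\pi/N$, and let $A_\delta=\{0,\delta,\dots,(k-1)\delta\}$. Then $\Lambda(A)\ge\Lambda(A_\delta)$ for every $A$.
\end{pro}

\begin{proof}
Each $A$ splits into \emph{blocks}, its maximal runs of cyclically consecutive points. Among the sets minimizing $\Lambda$, choose $A$ with a block $I$ as long as possible. Suppose $A$ has another block, and let $t_1$ be the first point of that block. Since $t_1-\delta\notin A$, Lemma~\ref{exchange} applies with $U=A+\delta$. As $\Lambda(U)=\Lambda(A)$ is the minimum, part (ii) shows that every $A_j$ is a minimizer. But one of the $u_j\notin A$ is the point just after $I$, and that $A_j$ has a block longer than $I$. This is a contradiction, so $A$ is a shift of $A_\delta$.
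\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
Now $G=\R$, and \eqref{GM} says that $\Lambda(A)\ge\Lambda_0:=\av{\log(W/P_k)}$. Suppose first that $A\subset\delta\Z$ with $\delta=2\pi/N$. Apply Proposition~\ref{discrete} to $\Gamma(t+\cdot)$ and average over $t$ to get $\Lambda(A)\ge\Lambda(A_\delta)$. Writing the determinant in terms of divided differences shows that $p(A_\delta+t)/\sigma(A_\delta)\to W(t)/P_k$ uniformly as $\delta\to0$. Replacing $N$ by its multiples therefore gives $\Lambda(A)\ge\Lambda_0$. Such sets $A$ are dense and $\Lambda$ is continuous, so \eqref{GM} follows.

If $\Gamma=uM\Theta$, then $p(A)=\det M\,\sigma(A)\prod_{t\in A}u(t)$ and $W=\det M\,u^kP_k$, so equality holds.

Conversely, suppose $\Lambda(A)=\Lambda_0$. Apply Lemma~\ref{exchange} with $U=A+\eta$, where $\eta>0$ is less than every gap of $A$. It gives $\Lambda(A_1)=\Lambda(U_1-\eta)=\Lambda_0$. These two sets are $A$ with $t_1$ moved by $\eta$ and by $-\eta$, and any point of $A$ can serve as $t_1$. So the set where $\Lambda=\Lambda_0$ is open, as well as closed, in the convex set
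$$
\mathcal C=\{t_1<\dots<t_k<t_1+2\pi\}.
$$
Hence $\Lambda\equiv\Lambda_0$, and equality always holds in Lemma~\ref{exchange}(ii).

Fix $t<u<t+2\pi$, and for increasing $(k-1)$-tuples $s$ in $(u,t+2\pi)$ put $D(s)=f(u,s)-f(t,s)$. The equality condition with $j=1$ says that $D$ takes the same value on any two strictly interlacing tuples. All tuples near $s$ interlace with one fixed small shift of $s$, so $D$ is locally constant, and hence constant. Letting $u\downarrow t$ shows that $\partial f(t,s)/\partial t$ depends on $t$ alone. As $f$ is symmetric, there is a function $b$ with $f=\sum_ib(t_i)$ on $\mathcal C$, and $b$ is periodic because $f$ is periodic in each variable. Thus $e^{-b}\Gamma$ and $\Theta$ have the same determinants. By Cramer's rule, $e^{-b}\Gamma=M\Theta$.
\end{proof}

We record three consequences that are not needed later. The first contains the conjecture of Tabachnikov \cite{Tab}, which asserts the same bound and equality case for the arithmetic mean. The inequality in it can also be obtained as a limit of Ogranovich's result.

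\begin{cor}
Let $\gamma$ be a simple closed star-shaped $C^1$ plane curve of period $2\pi$, with $\gamma(t+\pi)=-\gamma(t)$ and $\det(\gamma,\gamma')=1$. For $0<\alpha<\pi$, the geometric mean of $\det(\gamma(t),\gamma(t+\alpha))$ is at least $\sin\alpha$. Equality holds only for centered ellipses.
\end{cor}

\begin{proof}
Take $\Gamma(t)=\gamma(t/2)$ and $A=\{0,2\alpha\}$ in Theorem~\ref{thm:det}. Here $W=\frac12$, so in the equality case $u$ is constant.
\end{proof}

The second was proved for $k=2$, and conjectured for all $k$, in \cite{Og}.

\begin{cor}
Among $k\times N$ matrices with positive maximal minors, the ratio of the largest maximal minor to the smallest is least for the matrix with columns $\Theta(2\pi j/N)$, $0\le j<N$.
\end{cor}

\begin{proof}
By Proposition~\ref{discrete}, the ratio is always at least $\max_A\sigma(A)/\sigma(A_\delta)$. If $A$ has two or more blocks, Lemma~\ref{exchange}(i) for $\Theta$ and $U=A+\delta$ gives $\sigma(A)^2\ge2(\min\sigma)^2$. Hence $\min\sigma=\sigma(A_\delta)$.
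\end{proof}

The third is a Blaschke--Santal\'o inequality for differential equations of any order. The case $k=2$ is Schwartz's inequality \cite{S1}; for $k=3$ compare \cite{S2}.

\begin{cor}
If a smooth convex system satisfies an equation
$$
\Gamma^{(k)}+q_2\Gamma^{(k-2)}+q_3\Gamma^{(k-3)}+\dots+q_k\Gamma=0,
$$
then $\av{q_2}\le k(k^2-1)/24$. The bound is attained by $\Theta$.
\end{cor}

\begin{proof}
Here $W$ is constant. Take distinct $a_1,\dots,a_k$ with sum $0$, and expand $p(t+\delta a)$ by Taylor's formula. After division by $WP_k^{-1}\prod_{i<j}\delta|a_j-a_i|$, the result is
$$
1+\delta^2q_2(t)\Big(\frac{s_{11}(a)}{k(k-1)}-\frac{s_2(a)}{k(k+1)}\Big)+O(\delta^3),
$$
where the Schur polynomials are $s_2=-s_{11}=|a|^2/2$. Expanding $\sigma$ as well gives
$$
0\le\Lambda(\delta a)-\Lambda_0=\delta^2|a|^2\Big(\frac k{24}-\frac{\av{q_2}}{k^2-1}\Big)+O(\delta^3).
$$
For $\Theta$ the left inequality is an equality.
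\end{proof}

\section{Proof of the inequality for convex curves.}\label{sec:proof}

\subsection{Some lemmas.}
Let $k=2n+1$, and let $C$ denote constants depending only on $n$. For a smooth $y\colon\s\to\R^{2n}$ and $\Gamma=(1,y)$, put
\begin{align*}
\Delta_y(s_1,\dots,s_k)&=\det(\Gamma(s_1),\dots,\Gamma(s_k)),\\
\Delta_y^*(u,s_1,\dots,s_{k-2})&=\det(\Gamma(u),\Gamma'(u),\Gamma(s_1),\dots,\Gamma(s_{k-2})),\\
\mathcal E(y)&=\|\Delta_y-\Delta_z\|_{L^1(\s^k)}+\|\Delta^*_y-\Delta^*_z\|_{L^1(\s^{k-1})}.
\end{align*}
Then $T_y=|\Delta_y|/(2n)!$ is the volume of the simplex with vertices $y(s_i)$.

\begin{lem}\label{placing}
To each list $a_1,\dots,a_N$ of $N\ge k$ distinct points of $\s$ one can assign a family $\mathcal T$ of $k$-element subsets of the list such that

(i) For every regular $y$ and every $t$, the simplices spanned by $y(J+t)$, $J\in\mathcal T$, triangulate the convex hull of the points $y(a_i+t)$.

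(ii) $\{a_1,\dots,a_k\}\in\mathcal T$, and extending the list enlarges $\mathcal T$.

(iii) If $a_{k-1},\dots,a_N$ lie in increasing order in one component of $\s\setminus\{a_1,\dots,a_{k-2}\}$, then $\{a_1,\dots,a_{k-2},a_j,a_{j+1}\}\in\mathcal T$ for $k-1\le j<N$.
\end{lem}

\begin{lem}\label{deficit}
Let $(1,y)$ be a smooth convex system with $W_y\ge W_z$ everywhere, and let $\eps=V(y)-V(z)$. Then $\eps\ge0$. If $\eps\le1$, then $\mathcal E(y)\le C\sqrt\eps$.
\end{lem}

\begin{lem}\label{rebuild}
For every smooth $y\colon\s\to\R^{2n}$ there is an affine map $B$ with $\max|By-z|\le C\,\mathcal E(y)$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{placing}]
We use the standard placing triangulation. Start with the simplex on the first $k$ points. Add the others one at a time, joining each to the facets of the current convex hull that are visible from it. Which sets span facets, and which facets are visible, is decided by the signs of $\Delta_y$. Up to one overall sign, these depend only on the cyclic order of the $a_i$. This gives (i) and (ii).

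In (iii), the function $u\mapsto\Delta_y(u,a_j,a_1,\dots,a_{k-2})$ vanishes on the given component only at $a_j$, where it changes sign. So for $j\ge k$, the points $a_1,\dots,a_{k-2},a_j$ span a facet of the hull of the first $j$ points, and this facet is visible from the next point.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{deficit}]
Fix a $k$-element set $J$, and abbreviate $T_J(t)=T_y(J+t)$ and $T_J^0=T_z(J)$. By Theorem~\ref{thm:det}, the geometric mean of $T_J$ is at least $T_J^0$. Hence $\av{\sqrt{T_J}}\ge\sqrt{T^0_J}$, and so
\begin{equation}\label{hell}
\Big\langle\Big(\sqrt{T_J}-\sqrt{T^0_J}\Big)^2\Big\rangle\le\av{T_J}-T_J^0.
\end{equation}
Take any list, with family $\mathcal T$, and extend it to a dense sequence. Let $\mathcal T_N\supset\mathcal T$ be the family of the first $N$ terms. By Lemma~\ref{placing}(i), $\sum_{\mathcal T_N}T_J(t)\le V(y)$ for every $t$, while $\sum_{\mathcal T_N}T_J^0\to V(z)$. Summing \eqref{hell} over $\mathcal T_N$ shows that $\eps\ge0$, and that the left sides of \eqref{hell} for $J\in\mathcal T$ have sum at most $\eps$. If $\eps\le1$, Cauchy--Schwarz now gives
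\begin{equation}\label{L1}
\sum_{J\in\mathcal T}\av{|T_J-T_J^0|}\le\sqrt{2\eps\,(V(y)+V(z))}\le C\sqrt\eps.
\end{equation}

Since $\Delta_y$ and $\Delta_z$ have the same sign, $|\Delta_y-\Delta_z|=(2n)!\,|T_y-T_z|$. Every $J$ belongs to some $\mathcal T$, so integrating over $J$ gives $\|\Delta_y-\Delta_z\|_1\le C\sqrt\eps$.

Next fix distinct $s_1,\dots,s_{k-2}$ and a component $I$ of their complement. Use the list consisting of the $s_i$, followed by the points $u_j$ that divide $I$ into equal arcs of length $\delta$. Uniformly in $t$ and $j$,
$$
\Delta_y(u_j+t,u_{j+1}+t,s+t)=\delta\,\Delta^*_y(u_j+t,s+t)+O(\delta^2),
$$
and likewise for $z$. By Lemma~\ref{placing}(iii) and \eqref{L1}, letting $\delta\to0$ yields
$$
\int_I\int_\s|\Delta^*_y-\Delta^*_z|(u+t,s+t)\,dt\,du\le C\sqrt\eps.
$$
Sum over the $k-2$ components and integrate over $s$ to get $\|\Delta^*_y-\Delta^*_z\|_1\le C\sqrt\eps$.
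\end{proof}

\begin{proof}[Proof of Lemma~\ref{rebuild}]
Let $\eta=\mathcal E(y)$. We may assume $\eta$ is smaller than a constant depending on $n$, for otherwise $B=0$ will do. Put $Z=(1,z)$, and identify $\bigwedge^k\R^k$ with $\R$. For $j=1,2$, the products $Z(s_1)\wedge\dots\wedge Z(s_{k-j})$ span $\bigwedge^{k-j}\R^k$. So we can fix a continuous $\Psi_j\colon\s^{k-j}\to\bigwedge^j\R^k$ for which the linear map
$$
L_j^\Gamma\xi=\int_{\s^{k-j}}\big(\xi\wedge\Gamma(s_1)\wedge\dots\wedge\Gamma(s_{k-j})\big)\Psi_j(s)\,ds
$$
of $\bigwedge^j\R^k$ is the identity when $\Gamma=Z$.

For $\Gamma=(1,y)$ we have
$$
L_1^\Gamma\Gamma(t)-Z(t)=\int_{\s^{k-1}}(\Delta_y-\Delta_z)(t,s)\Psi_1(s)\,ds.
$$
Let $Bv$ consist of the last $2n$ coordinates of $L_1^\Gamma(1,v)$, and put $w=By$ and $Y=(1,w)$. Then $\|w-z\|_1\le C\eta$. By multilinearity it follows that
$$
\|\Delta_w-\Delta_z\|_1\le C\eta,\qquad\|L_2^Y-\mathrm{Id}\|\le C\eta.
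$$
If $b$ is the determinant of the linear part of $B$, then $\Delta_w=b\Delta_y$ and $\Delta_w^*=b\Delta_y^*$. As both $\Delta_y$ and $b\Delta_y$ are within $C\eta$ of $\Delta_z$ in $L^1$, we have $|b-1|\le C\eta$. Therefore $\|\Delta^*_w-\Delta^*_z\|_1\le C\eta$. Now
$$
L_2^Y\big(Y\wedge Y'\big)(u)-\big(Z\wedge Z'\big)(u)=\int_{\s^{k-2}}(\Delta^*_w-\Delta^*_z)(u,s)\Psi_2(s)\,ds.
$$
Applying $(L_2^Y)^{-1}$, which is within $C\eta$ of the identity, gives $\|Y\wedge Y'-Z\wedge Z'\|_1\le C\eta$. The first coordinates of $Y$ and $Z$ equal $1$, so the coordinates of $w'-z'$ are among those of $Y\wedge Y'-Z\wedge Z'$. Hence
$$
\max|w-z|\le\|w-z\|_1+\|w'-z'\|_1\le C\eta.\qedhere
$$
\end{proof}

\subsection{Outline of the Proof.}
The lemmas give \eqref{stab} for a regular curve, with affine arc length replaced by any smaller smooth positive density. The constant does not depend on the curve, so we can pass to the limit in \eqref{adm}. It then remains to examine equality and the exponent.

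\subsection{The Proof.}
{\bf Part I.} Let $x$ be regular, and let $\psi$ be smooth with $0<\psi\le|W_x|^{1/\kappa}$. Put
$$
\Omega=\int_\s\psi,\qquad\tau(t)=\frac{2\pi}\Omega\int_0^t\psi,\qquad\lambda=\frac{(\Omega/2\pi)^\kappa}{W_z}.
$$
Under the change of parameter $\tau$, the Wronskian is divided by $(\tau')^\kappa$. So $x\circ\tau^{-1}$ has Wronskian at least $\lambda W_z$ in absolute value. A linear map of determinant $\pm1/\lambda$ takes this curve to a curve $y$ as in Lemma~\ref{deficit}, and by \eqref{rho}
$$
\eps=\frac{V(x)}\lambda-V(z)=V(z)\Big(\frac{V(x)}{\varrho_n\Omega^\kappa}-1\Big).
$$
Lemmas~\ref{deficit} and~\ref{rebuild} show that $V(x)\ge\varrho_n\Omega^\kappa$ and that, for some affine $B$,
\begin{equation}\label{smooth}
\max_t|Bx(t)-z(\tau(t))|^2\le C\Big(\frac{V(x)}{\varrho_n\Omega^\kappa}-1\Big).
\end{equation}
(If $\eps>1$, take $B=0$.)

\medskip
{\bf Part II.} Let $\phi$ be an affine density for $x$, let $x_m$ be as in \eqref{adm}, and put $\phi_m=|W_{x_m}|^{1/\kappa}$. By Part I, $V(x_m)\ge\varrho_n(\int_\s\phi_m)^\kappa$. Since $V(x_m)\to V(x)$, Fatou's lemma gives \eqref{iso}. In particular $\phi$ is integrable.

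Assume $\Omega>0$, and choose positive continuous $\chi_m\to\phi$ in $L^1$. By dominated convergence $(\phi-\phi_m)_+\to0$ in $L^1$, so $\min(\chi_m,\phi_m)\to\phi$ in $L^1$. Approximating this minimum from below gives smooth $\psi_m$ with $0<\psi_m\le\phi_m$ and $\psi_m\to\phi$ in $L^1$. Apply \eqref{smooth} to $x_m$ and $\psi_m$. The corresponding $\Omega_m$ tend to $\Omega$, and the $\tau_m$ tend uniformly to $\tau$. The curves $B_mx_m$ are uniformly bounded and $x$ lies in no hyperplane, so a subsequence of the $B_m$ converges to an affine map $B$. In the limit we get \eqref{stab}, with $c_n=1/C$.

\medskip
{\bf Part III.} By \eqref{rho} and affine invariance, equality holds in \eqref{iso} for the non-degenerate affine images of $z$. Conversely, equality implies $\Omega>0$, and then $Bx=z\circ\tau$ by \eqref{stab}. As $\tau$ is onto, $B$ is invertible and $x$ traces $B^{-1}z$.

Finally, choose a smooth $v\colon\s\to\R^{2n}$ that is not the sum of an affine function of $z$ and a field tangent to $z$. For small $\eta$ the curve $x=z+\eta v$ is regular. The quantity $V(x)/(\varrho_n\Omega^\kappa)-1$ is non-negative and vanishes at $\eta=0$. It is smooth in $\eta$, because for convex curves $V$ is a constant multiple of
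$$
\int_{\s^n}\det\big(x(t_1),x'(t_1),\dots,x(t_n),x'(t_n)\big)\,dt
$$
by Schoenberg's volume formula \cite{Sch}. Hence it is $O(\eta^2)$. Also $\tau=t+\eta\beta(t)+O(\eta^2)$ for a smooth function $\beta$. Suppose $\max|Bx-z\circ\tau|=o(\eta)$ along a sequence $\eta\to0$. Then $B=\mathrm{Id}+O(\eta)$, and a limit point $B_1$ of $(B-\mathrm{Id})/\eta$ satisfies $v+B_1z=\beta z'$. This contradicts the choice of $v$. So the exponent $2$ is optimal, and Theorem~\ref{thm:main} is proved. \qed

\end{document}
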